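\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dy}{\,\mathrm{d}y}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\ds}{\,\mathrm{d}s}
\newcommand{\dS}{\,\mathrm{d}S}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Eh}{E_{\mathrm{h}}}
\newcommand{\El}{E_{\mathrm{l}}}
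\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Ideal fluids and largely deforming structures]{Ideal fluids interacting with largely deforming elastic shells and visco-elastic bulk solids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the incompressible Euler equations coupled to a geometrically nonlinear structure, which is either an undamped closed shell or a visco-elastic bulk solid. The elastic energy is non-convex and contains a higher gradient. The displacement is restricted neither in size nor in direction. We prove that weak solutions satisfying the energy inequality exist, for data of arbitrary size, until the structure touches itself or the container. The result covers three-dimensional irrotational flows without any symmetry, planar flows with vorticity in $L^p$, $p\geq2$, and axisymmetric flows with azimuthal vorticity. For an enclosed fluid the solutions are global below an energy threshold. The proof treats the vorticity as a gyroscopic force in a Lagrangian system and delays it in time. This decouples its transport from the motion of the structure and leaves the energy balance exact.
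\end{abstract}

\maketitle

\section{Introduction}

An elastic structure in contact with an inviscid liquid is the basic model of hydroelasticity. It describes waves under ice, liquid in flexible tanks and vibrations of submerged bodies; see \cite{PT} for the modelling of hydroelastic waves. Mathematically it is a free boundary problem for the Euler equations in which the boundary obeys a nonlinear evolution equation of its own.

For viscous fluids, weak solutions are available even when the structure deforms strongly. Bene\v{s}ov\'a, Kampschulte and Schwarzacher \cite{BeKS} construct them for a second-grade visco-elastic solid up to the first collision, and \cite{CKS} allows the fluid to slip along the solid. These works obtain the compactness of the fluid velocity from the viscosity.

Much less is known for the Euler equations. Smooth solutions exist for short times for hydroelastic waves \cite{AS} and for a fluid under a linear or nonlinear plate \cite{KT,BKMT}. For an immersed elastic body, local analytic solutions of a kinematically coupled model were found in \cite{KTX}. The first global weak solutions without damping are due to Alazard, Kukavica and Tuffaha \cite{AKT}. Alazard, Shao and Yang \cite{ASY} then proved global well-posedness on the line, and a damped variant is treated in \cite{WY}. These global results concern a \emph{planar}, \emph{irrotational} flow under a \emph{linear} beam which moves in one fixed direction. (It is remarked in \cite{AKT} that a three-dimensional version could be obtained for a linear plate of order higher than four.) Long-time results with vorticity are known for rigid bodies in the plane \cite{ORT,GS,GLMS}. For deformable bodies with finitely many degrees of freedom in a potential flow we refer to \cite{Mu}. In this paper we give a large-data existence theory which includes three dimensions, vorticity, and nonlinear elasticity with unrestricted displacement.

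We now describe the model. The container $\Omega$ is a bounded Lipschitz domain in $\R^n$, $n\in\{2,3\}$, or all of $\R^n$. The structure has a compact reference configuration $M$ and is described by its deformation $\eta(t):M\to\Omega$. The fluid has unit density and fills a bounded component $F(t)$ of $\Omega\setminus\eta(t,M)$, with outer normal $\bn$. Thus it may surround the structure or be enclosed by it. We denote by $\Gamma\subset M$ the wet part of the structure. The velocity $u$ and the pressure $P$ satisfy
\begin{align}
\partial_tu+\dv(u\otimes u)+\nabla P=0,\qquad \dv u&=0&&\text{in }F(t),\label{eq:euler}\\
u\cdot\bn=(\partial_t\eta\circ\eta^{-1})\cdot\bn\ \text{ on }\eta(t,\Gamma),\qquad u\cdot\bn&=0&&\text{on }\partial F(t)\cap\partial\Omega.\label{eq:slip}
\end{align}
The structure has density $\varrho_s>0$, elastic energy $E$ and dissipation potential $R$. It is driven by the pressure, that is
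\begin{equation}\label{eq:solid}
\varrho_s\int_M\partial_t^2\eta\cdot\varphi\dy+\langle DE(\eta)+D_2R(\eta,\partial_t\eta),\varphi\rangle=\int_{\eta(t,\Gamma)}P\,(\varphi\circ\eta^{-1})\cdot\bn\dS
\end{equation}
for all $\varphi:M\to\R^n$. We prescribe $(\eta,\partial_t\eta,u)=(\eta_0,\eta_1,u_0)$ at $t=0$.

We treat two kinds of structure. For a \emph{shell}, $M$ is a closed hypersurface and $R=0$, so the system has no dissipation at all. Typical energies are
\begin{equation}\label{eq:exshell}
\begin{aligned}
E(\eta)&=\int_M\Big(\mathcal W(y,\nabla\eta)+\frac\kappa2|\nabla^3\eta|^2\Big)\dy+\kappa_b\int_M\mathsf H_\eta^2\dS_\eta&&\text{if }n=3,\\
E(\eta)&=\int_M\Big(\mathcal W(y,\eta')+\frac\kappa2|\eta''|^2\Big)\dy&&\text{if }n=2,
\end{aligned}
\end{equation}
with $\kappa>0$ and $\kappa_b\geq0$. Here $\mathsf H_\eta$ is the mean of the principal curvatures and $\dd S_\eta$ the area element of the deformed surface. For a \emph{bulk solid}, $M=\overline Q$ with $Q\subset\R^n$ open, and we have in mind
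\begin{equation}\label{eq:exbulk}
E(\eta)=\int_Q\Big(\mathcal W(\nabla\eta)+\frac\kappa q|\nabla^2\eta|^q\Big)\dy,\qquad R(\eta,v)=\frac\mu2\int_Q|\nabla v^\top\nabla\eta+\nabla\eta^\top\nabla v|^2\dy
\end{equation}
with $q>n$ and $\mu>0$, as in \cite{BeKS}. The density $\mathcal W$ blows up under total compression and need not have any convexity property. A short form of our result is the following; the full statement is Theorem \ref{thm:main}.

\begin{theorem}\label{thm:intro}
Let the data be compatible, free of contact and of finite energy, and let $2\leq p\leq\infty$. Assume one of the following.
\begin{itemize}
\item $n=2$ and $\curl u_0\in L^p$.
\item $n=3$ and $\curl u_0=0$.
\item $n=3$, the problem is axisymmetric, and $\curl u_0=\omega_0\,(-x_2,x_1,0)$ with $\omega_0\in L^p$.
\end{itemize}
Then \eqref{eq:euler}--\eqref{eq:solid} has a weak solution on $[0,T_*)$ which satisfies
\begin{equation}\label{eq:energy}
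\begin{gathered}
\mathscr E(t)+2\int_0^tR(\eta,\partial_t\eta)\ds\leq\mathscr E_0\quad\text{for a.a. }t,\\
\mathscr E(t)=\frac12\int_{F(t)}|u|^2\dx+\frac{\varrho_s}2\int_M|\partial_t\eta|^2\dy+E(\eta),
\end{gathered}
\end{equation}
where $\mathscr E_0$ is the energy of the data. Either $T_*=\infty$, or the structure touches itself or $\partial\Omega$ at time $T_*$.
\end{theorem}

One should not expect to exclude contact in general, since even rigid bodies collide in an ideal fluid \cite{HM}. For an enclosed fluid it is excluded below an energy threshold. For the three-dimensional shell in \eqref{eq:exshell} it suffices that $\mathscr E_0<8\pi\kappa_b$, see Corollary \ref{cor:global}. The higher gradient ($\kappa>0$) and the viscosity of the bulk solid are essential for our proof. We make no claim about uniqueness or about general three-dimensional vorticity.

Let us outline the argument. The energy controls no derivative of $u$. Compactness has to come from the transport of vorticity, as in \cite{Yu,UY}, and from the square integrability of the velocity of the interface. So we need approximations which respect both the energy and the transport. We regard fluid and structure as one Lagrangian system, on which the vorticity acts as a gyroscopic force. For rigid bodies this point of view goes back to Kirchhoff and is developed in \cite{GLMS}. The pressure is eliminated and the Bernoulli term becomes a volume integral, a device which is also central in \cite{AKT}.

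A gyroscopic force does no work, whatever its coefficient. We may therefore evaluate the vorticity at the earlier time $t-h$ without disturbing the energy balance. On each interval of length $h$ we first solve an ordinary differential equation and then a linear transport equation. The idea of a time delay compatible with the energy is taken from \cite{BeKS}, and it is combined with a transported density in \cite{BrKS}. In those papers the delayed quantity is the velocity in the inertial term. Here the delay violates Kelvin's circulation theorem, but only by $O(h)$ at a fixed Galerkin level (Section \ref{sec:delay}).

In Section \ref{sec:limit} we prove strong convergence of the fluid velocity, one time at a time, from the positivity of the added mass. We pass to the limit with test functions that are fixed on the structure. In this way the undamped shell requires no strong convergence of its velocity or of its highest derivatives. The limit equation is written in auxiliary coordinates for the fluid. In Section \ref{sec:euler} we show that it does not depend on how a test function is extended into the fluid, and this yields the Eulerian weak formulation.

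\section{Preliminaries}

\subsection{Assumptions}\label{sec:ass}
Let $H=L^2(M;\R^n)$ with $(v,v')_H=\varrho_s\int_Mv\cdot v'\dy$. We consider two cases.
\begin{itemize}
\item[(S)] $M\subset\R^n$ is a smooth closed embedded hypersurface. We set $V=W^{n,2}(M;\R^n)$, $Y=H$, $\Eh(\eta)=\frac\kappa2\int_M|\nabla^n\eta|^2\dy$ and $R=0$. The set $\mathcal O\subset V$ consists of the immersions.
\item[(B)] $M=\overline Q$ for a bounded Lipschitz open set $Q\subset\R^n$. We set $V=W^{2,q}(Q;\R^n)$ with $q>n$, $Y=W^{1,2}(Q;\R^n)$, $\Eh(\eta)=\frac\kappa q\int_Q|\nabla^2\eta|^q\dy$, and $R$ is given by \eqref{eq:exbulk}. The set $\mathcal O\subset V$ consists of the maps with $\det\nabla\eta>0$ on $\overline Q$.
\end{itemize}
The set $M$ may have several components. In both cases $V$ embeds compactly into $C^1(M;\R^n)$, and $\mathcal O$ is open.

\begin{assumption}[Elastic energy]\label{ass:E}
We have $E=\Eh+\El$, where $\El:\mathcal O\to[0,\infty)$ satisfies the following.
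\begin{itemize}
\item[E1] $\El$ is differentiable and $D\El:\mathcal O\to V^*$ is locally Lipschitz. If $\eta_j,\eta\in\mathcal O$ and $\eta_j\rightharpoonup\eta$ in $V$, then $\El(\eta_j)\to\El(\eta)$ and $D\El(\eta_j)\to D\El(\eta)$ in $V^*$.
\item[E2] If $\eta_j\in\mathcal O$, $\eta_j\rightharpoonup\eta$ in $V$ and $\sup_jE(\eta_j)<\infty$, then $\eta\in\mathcal O$.
\end{itemize}
\end{assumption}

It follows that the sets $\{\eta\in\mathcal O:E(\eta)\leq c,\ \|\eta\|_H\leq c'\}$ are weakly compact in $V$ and that $DE$ is bounded on them.

\begin{remark}
The energies \eqref{eq:exshell} and \eqref{eq:exbulk} satisfy Assumption \ref{ass:E} if $\mathcal W\geq0$ is $C^2$ on non-degenerate gradients and $\mathcal W\geq c\,j^{-a}-C$. Here $j$ is the Jacobian of $\eta$, and $a>2$ in case (S), $a>\frac{nq}{q-n}$ in case (B). Indeed, $\El$ is of class $C^2$ on an open subset of $C^1(M)$, or of $W^{2,4}(M)$ if the curvature term is present, and $V$ embeds compactly into this space. This gives E1. For E2 we argue as in \cite{HK}. By Fatou's lemma $j^{-a}$ is integrable for the limit, which is incompatible with a zero of the H\"older continuous function $j$.
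\end{remark}

The three classes of flows in Theorem \ref{thm:intro} all have the form $\curl u=\omega\bk$ with a scalar $\omega$.
\begin{itemize}
\item[(F1)] $n=2$, $\bk=1$ and $a^\perp=(-a_2,a_1)$.
\item[(F2)] $n=3$, $\bk=0$, $a^\perp=0$ and $\omega=0$.
\item[(F3)] $n=3$, $\bk(x)=(-x_2,x_1,0)$ and $a^\perp=\bk\times a$. The sets $\Omega$ and $M$ are invariant under the rotations $O$ about the $x_3$-axis, and $E(O^\top\eta(O\,\cdot))=E(\eta)$. Data and solutions are equivariant, that is $a(Ox)=Oa(x)$ for vector fields and $\omega(Ox)=\omega(x)$ for scalars.
\end{itemize}
We write $(\nabla a)_{ij}=\partial_ja_i$ and $\Curl a=\nabla a-\nabla a^\top$. In all three cases
\begin{equation}\label{eq:perp}
\curl a=s\bk\ \Longrightarrow\ (\Curl a)z=s\,z^\perp,\qquad\qquad\curl(a^\perp)=(\dv a)\,\bk.
\end{equation}
In case (F3) the second identity holds for equivariant $a$, because then $(\bk\cdot\nabla)a=(a\cdot\nabla)\bk$.

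\subsection{Variable domains}\label{sec:domains}
We call $\eta\in\mathcal O$ \emph{contact-free} if it is injective on $M$ and $\eta(M)\subset\Omega$.

\begin{lemma}\label{lem:chart}
Let $\bar\eta$ be contact-free. There is a bounded linear operator $L:H\to L^2(\R^n;\R^n)$, whose values are supported in a fixed compact subset of $\Omega$, such that
\begin{itemize}
\item[(a)] $L:Y\to L^2(\R^n;\R^n)$ and $L:V\to C^1(\R^n;\R^n)$ are compact;
\item[(b)] $(Lv)\circ\bar\eta=v$ for all $v\in V$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (B) let $\mathcal E$ be Stein's extension operator and $\Theta=\mathcal E\bar\eta$. In case (S) let $\nu_M$ be a unit normal of $M$ and $d$ a smooth field on $M$ which is transversal to the immersion $\bar\eta$. For small $|s|$ set
\[
\Theta(y+s\nu_M(y))=\bar\eta(y)+s\,d(y),\qquad(\mathcal Ev)(y+s\nu_M(y))=(e^{s^2\Delta_M}v)(y).
\]
Expansion in eigenfunctions of $\Delta_M$ shows that this $\mathcal E$ maps $W^{r,2}(M)$ boundedly to $W^{r+1/2,2}$ for all $r\geq0$.

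In both cases $\Theta$ is $C^1$, is injective on $M$ and has an invertible differential there. So it is a $C^1$-diffeomorphism from a neighbourhood of $M$ onto an open subset of $\Omega$. Let $\chi$ be a cut-off function supported in that neighbourhood with $\chi=1$ on $M$, and put $Lv=(\chi\mathcal Ev)\circ\Theta^{-1}$. Then (b) is clear, and (a) follows from the compact Sobolev embeddings.
\end{proof}

We set $\|v\|_*=\|Lv\|_{C^1}$. This norm controls $\|v\|_{C^1(M)}$ by (b). By (a), for every $\varepsilon>0$,
\begin{equation}\label{eq:ehrling}
\|v\|_*\leq\varepsilon\|v\|_V+C_\varepsilon\|v\|_H.
\end{equation}
If $\eta\in V$ and $\|\eta-\bar\eta\|_*\leq\frac12$, then
\[
\Psi_\eta:=\mathrm{id}+L(\eta-\bar\eta)
\]
is a $C^1$-diffeomorphism of $\R^n$ which preserves $\Omega$ and satisfies $\Psi_\eta\circ\bar\eta=\eta$. In particular, $\eta$ is contact-free and $\Psi_\eta$ maps the components of $\Omega\setminus\bar\eta(M)$ onto those of $\Omega\setminus\eta(M)$. These components are Lipschitz domains, since $C^1$-diffeomorphisms preserve this class \cite{HMT}.

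Let $\eta_0$ be contact-free and let $F_0$ be a bounded component of $\Omega\setminus\eta_0(M)$. Then $\partial F_0\setminus\partial\Omega=\eta_0(\Gamma)$, where $\Gamma$ is a non-empty union of components of $M$ in case (S) and of $\partial Q$ in case (B). In both cases the trace $Y\to L^2(\Gamma;\R^n)$ is bounded. Consider a path of contact-free deformations which starts at $\eta_0$, is locally bounded in $V$ and is continuous in $H$. By \eqref{eq:ehrling}, the maps $\Psi_\eta$ carry $F_0$ along this path to bounded components $F(t)$ of $\Omega\setminus\eta(t,M)$. These always lie on the same side of $\eta(t,\Gamma)$, so they do not depend on the choices of $\bar\eta$ and $L$.

\subsection{Weak solutions and the main theorem}\label{sec:weak}
The weak form of $\dv u=0$ and \eqref{eq:slip} is
\begin{equation}\label{eq:kin}
\int_{F(t)}u\cdot\nabla f\dx=\int_{\eta(t,\Gamma)}f\,(\partial_t\eta\circ\eta^{-1})\cdot\bn\dS\qquad\text{for all }f\in W^{1,2}(F(t)).
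\end{equation}
Fix $p\in[2,\infty]$. We call the data \emph{admissible} if $\eta_0$ and $F_0$ are as above, $\eta_1\in H$, $u_0\in L^2(F_0;\R^n)$, $\curl u_0=\omega_0\bk$ with $\omega_0\in L^p(F_0)$, and $(\eta_0,\eta_1,u_0)$ satisfies \eqref{eq:kin}. In case (B), where $\eta_1$ has no trace, we require \eqref{eq:kin} for the data only when $f$ vanishes on $\eta_0(\Gamma)$.

For $T>0$ let $\mathcal Y_T=L^\infty(0,T;V)\cap W^{1,2}(0,T;Y)$.

\begin{definition}\label{def:weak}
A pair $(\eta,u)$ is a \emph{weak solution} on $[0,T_*)$ if the following holds.
\begin{itemize}
\item We have $\eta\in\mathcal Y_T$ for all $T<T_*$, $\eta(0)=\eta_0$, and each $\eta(t)$ is contact-free. The function $u$, extended by zero outside $F(t)$, belongs to $L^\infty(0,T_*;L^2(\R^n;\R^n))$.
\item The kinematic condition \eqref{eq:kin} and the energy inequality \eqref{eq:energy} hold for a.a.\ $t$.
\item The momentum equation
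\begin{equation}\label{eq:mom}
\begin{aligned}
&\int_0^T\!\!\int_{F(t)}\big(u\cdot\partial_tb+u\otimes u:\nabla b\big)\dx\dt+\int_0^T(\partial_t\eta,\partial_t\varphi)_H\dt\\
&\quad+\int_{F_0}u_0\cdot b(0)\dx+(\eta_1,\varphi(0))_H=\int_0^T\langle DE(\eta)+D_2R(\eta,\partial_t\eta),\varphi\rangle\dt
\end{aligned}
\end{equation}
holds for all $T<T_*$, $b\in C_c^\infty([0,T)\times\Omega;\R^n)$ and $\varphi\in\mathcal Y_T$ such that $\varphi(T)=0$, $\dv b(t)=0$ in $F(t)$, and $\varphi=b\circ\eta$ on $\Gamma$.
\end{itemize}
\end{definition}

For each such $b$, the function $\varphi=b\circ\eta$ is admissible. A smooth weak solution solves \eqref{eq:euler}--\eqref{eq:solid}. Indeed, test functions supported in the fluid produce the pressure. Every smooth $\varphi$ with zero flux through $\eta(\Gamma)$ has a solenoidal extension $b$, so \eqref{eq:solid} follows after adding a function of time to $P$.

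\begin{theorem}\label{thm:main}
Assume {\rm(S)} or {\rm(B)}, Assumption \ref{ass:E}, and one of {\rm(F1)--(F3)}. For all admissible data there is a weak solution on an interval $[0,T_*)$, $T_*\in(0,\infty]$, such that
\begin{equation}\label{eq:vort}
\curl u(t)=\omega(t)\bk,\qquad\|\omega(t)\|_{L^p(F(t))}\leq\|\omega_0\|_{L^p(F_0)}\qquad\text{for a.a. }t.
\end{equation}
If $T_*<\infty$, then $\eta(t)$ converges weakly in $V$, as $t\to T_*$, to some $\eta(T_*)\in\mathcal O$ which is not injective or whose image meets $\partial\Omega$.
\end{theorem}

\begin{corollary}\label{cor:global}
Let $\Omega=\R^n$ and $e_*=\inf\{E(\eta):\eta\in\mathcal O\text{ not injective}\}$. If $\mathscr E_0<e_*$, then $T_*=\infty$. For the three-dimensional shell in \eqref{eq:exshell} we have $e_*\geq8\pi\kappa_b$. For the solid \eqref{eq:exbulk} we have $e_*>0$ if $Q$ is connected and $\mathcal W(\nabla\eta)\geq c|\nabla\eta|^2-C$.
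\end{corollary}

For comparison, a round sphere on which $\mathcal W$ vanishes has energy $4\pi\kappa_b+O(\kappa)$.

\subsection{The fluid in reference coordinates}\label{sec:ref}
From here until the end of Section \ref{sec:back} we fix a contact-free $\bar\eta$, an operator $L$ from Lemma \ref{lem:chart}, and a bounded component $F$ of $\Omega\setminus\bar\eta(M)$ with outer normal $\nu$. Let $L^2_\sigma$ be the orthogonal complement of $\nabla W^{1,2}(F)$ in $L^2(F;\R^n)$, and let $\mathbb P$ be the projection onto it. Let $X$ be the space of fields in $L^2(F;\R^n)$ with square integrable curl. We use three known facts on bounded Lipschitz domains.
\begin{itemize}
\item $C^\infty(\overline F;\R^n)$ is dense in $X$, see \cite[Ch.~I, \S2]{GR}.
\item $X\cap L^2_\sigma$ embeds compactly into $L^2$, see \cite{Pi}.
\item The Bogovski\u{\i} operator $\mathcal B$ is bounded from $L^r(F)$ to $W^{1,r}_0(F;\R^n)$ for $1<r<\infty$, and from $W^{1,2}(F)^*$ to $L^2(F;\R^n)$, see \cite{GHH}. If $\ell(1)=0$, then $\int_F\mathcal B\ell\cdot\nabla f\dx=-\ell(f)$ for all $f\in W^{1,2}(F)$.
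\end{itemize}
In case (F3), $\bar\eta$ is equivariant. We then average $L$ and $\mathcal B$ over the rotations, which makes them equivariant and preserves their properties. We also replace $V$, $Y$, $H$ and $L^2_\sigma$ by their equivariant subspaces. All constructions below respect the symmetry.

For $\Psi=\Psi_\eta$ and $\xi\in C^1(\overline F;\R^n)$ we write
\begin{gather*}
A=\nabla\Psi,\qquad J=\det A,\qquad K=JA^{-1},\qquad\mathbb A=JA^{-1}A^{-\top},\\
\D\xi=\nabla\xi\,A^{-1},\qquad K'[\xi]=K\big((\tr\D\xi)\mathbb I-\D\xi\big).
\end{gather*}
The matrix $K'[\xi]$ is the derivative of $K$ when $\Psi$ is varied in the direction $\xi$. To a field $u$ on $\Psi(F)$ we associate
\[
\hat u=u\circ\Psi,\qquad\alpha=A^\top\hat u,\qquad U=K\hat u=\mathbb A\alpha,
\]
so that $\int_{\Psi(F)}|u|^2\dx=\int_F\alpha\cdot U\dx$. The rule
\begin{equation}\label{eq:pull}
\Curl\alpha=A^\top(\Curl u\circ\Psi)A
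\end{equation}
extends by approximation to $C^1$-diffeomorphisms and to fields with square integrable curl. It shows that
\begin{equation}\label{eq:theta}
\curl u=\omega\bk\quad\Longleftrightarrow\quad\curl\alpha=J\theta\bk,\qquad\text{where }\theta=\omega\circ\Psi.
\end{equation}
In case (F3) we used here that $A\bk=\bk\circ\Psi$.

The velocity of a shell has no derivatives, so we record boundary values separately. Let $\mathbb L=L^2(F;\R^n)\times L^2(\partial F;\R^n)$. Continuous fields on $\overline F$ are elements of $\mathbb L$, continuous matrix fields act on $\mathbb L$, and $L$ extends from $V$ to a bounded operator $Y\to\mathbb L$. We define bounded operators $\Div:\mathbb L\to W^{1,2}(F)^*$ and $\Pi:\mathbb L\to L^2(F;\R^n)$ by
\[
(\Div G)(f)=\int_{\partial F}f\,G\cdot\nu\dS-\int_FG\cdot\nabla f\dx,\qquad\Pi G=G-\mathcal B\Div G.
\]
If $\int_{\partial F}G\cdot\nu\dS=0$, then
\begin{equation}\label{eq:Pi}
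\int_F\Pi G\cdot\nabla f\dx=\int_{\partial F}f\,G\cdot\nu\dS\qquad\text{for all }f\in W^{1,2}(F).
\end{equation}
Piola's identity reads
\begin{equation}\label{eq:piola}
\Div(K\xi)=J\tr\D\xi\qquad\text{for }\xi\in C^1(\overline F;\R^n).
\end{equation}
For $v\in Y$ we set
\[
\ell_{\eta,v}(f)=\int_{\partial F}f\,KLv\cdot\nu\dS,\qquad\lambda_\eta(v)=\ell_{\eta,v}(1).
\]
By \eqref{eq:piola}, $\lambda_\eta$ is the derivative of the volume $\int_FJ\dx$ with respect to $\eta\in V$. The kinematic condition \eqref{eq:kin} becomes
\begin{equation}\label{eq:kinref}
\int_FU\cdot\nabla f\dx=\ell_{\eta,\partial_t\eta}(f)\qquad\text{for all }f\in W^{1,2}(F).
\end{equation}

Since $\Gamma\neq\emptyset$, there is $\zeta\in V$ with $\lambda_{\bar\eta}(\zeta)=1$. We fix $\delta\in(0,\frac14]$ so small that for all $\eta$ in $\mathcal U=\{\eta\in V:\|\eta-\bar\eta\|_*<2\delta\}$
\begin{equation}\label{eq:korn}
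\lambda_\eta(\zeta)\geq\tfrac12,\qquad\|v\|_Y^2\leq C\big(R(\eta,v)+\|v\|_H^2\big)\quad\text{for all }v\in Y.
\end{equation}
The second inequality is trivial in case (S). In case (B) and for $\eta=\bar\eta$ it is Korn's inequality for $v\circ\bar\eta^{-1}$ on $\bar\eta(Q)$, and it persists under small $C^1$-perturbations of $\bar\eta$.

\begin{lemma}\label{lem:neumann}
Let $\eta\in\mathcal U$, $\beta\in L^2_\sigma$ and $\ell\in W^{1,2}(F)^*$ with $\ell(1)=0$. There is a unique field $\alpha=\mathfrak a(\eta,\beta,\ell)\in L^2(F;\R^n)$ such that
\[
\mathbb P\alpha=\beta,\qquad\int_F\mathbb A\alpha\cdot\nabla f\dx=\ell(f)\quad\text{for all }f\in W^{1,2}(F).
\]
The map $\mathfrak a$ is linear in $(\beta,\ell)$ and jointly continuous when $\mathcal U$ carries the norm $\|\cdot\|_*$. Moreover, if $\|\eta_j-\eta\|_*\to0$ and $v_j\rightharpoonup v$ in $Y$, then $\ell_{\eta_j,v_j}\to\ell_{\eta,v}$ strongly.
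\end{lemma}

\begin{proof}
Write $\alpha=\beta+\nabla\phi$ and apply the Lax--Milgram lemma. The coefficient $\mathbb A$ is uniformly elliptic and depends continuously on $\eta$ in the supremum norm, which gives the continuity. The last claim holds because the trace $W^{1,2}(F)\to L^2(\partial F)$ is compact.
\end{proof}

\subsection{The transport equation with a rough velocity}
We need only existence for the transport equation, and this requires no regularity of the velocity. The regularisation in the proof is the one from \cite[Sec.~8.1]{AGS}.

\begin{lemma}\label{lem:transport}
Let $J\in C([t_0,t_1]\times\overline F)$ be positive and $m\in C([t_0,t_1];L^2(F;\R^n))$. Assume that $\ddt\int_FJf\dx=\int_Fm\cdot\nabla f\dx$ for all $f\in C_c^\infty(\R^n)$. For every initial value $\theta(t_0)\in L^\infty(F)$ there is a weakly$^*$ continuous $\theta:[t_0,t_1]\to L^\infty(F)$ with
\begin{equation}\label{eq:transport}
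\ddt\int_FJ\theta f\dx=\int_F\theta\,m\cdot\nabla f\dx\qquad\text{for all }f\in C_c^\infty(\R^n)
\end{equation}
and $\|(J^{1/r}\theta)(t)\|_{L^r(F)}\leq\|(J^{1/r}\theta)(t_0)\|_{L^r(F)}$ for all $t$ and all $r\in[1,\infty]$.
\end{lemma}

\begin{proof}
Extend $J$, $m$ and $\theta(t_0)$ by zero, so that $\partial_tJ+\dv m=0$ in $\R^n$. Let $J_\varepsilon$ and $m_\varepsilon$ be the convolutions with the probability density $k_\varepsilon(x)=c_\varepsilon\exp(-\sqrt{1+|x|^2/\varepsilon^2})$. Each derivative of $k_\varepsilon$ is bounded by a multiple of $k_\varepsilon$, and $k_\varepsilon(x-y)\leq C_\varepsilon k_\varepsilon(x-y')$ for $y,y'\in F$. Hence $m_\varepsilon/J_\varepsilon$ is bounded together with its spatial derivatives. Its flow pushes $J_\varepsilon(t_0)\dx$ forward to $J_\varepsilon(t)\dx$.

Let $\theta_\varepsilon$ be constant along this flow with initial value $\theta(t_0)$. Then $\partial_t(J_\varepsilon\theta_\varepsilon)+\dv(\theta_\varepsilon m_\varepsilon)=0$, and both $\|\theta_\varepsilon\|_{L^\infty}$ and $\int J_\varepsilon|\theta_\varepsilon|^r\dx$ are constant in time. We have $J_\varepsilon\to J$ and $m_\varepsilon\to m$ in $C([t_0,t_1];L^1(\R^n))$. By the Arzel\`a--Ascoli theorem a subsequence satisfies $\theta_\varepsilon(t)\rightharpoonup^*\theta(t)$ in $L^\infty(F)$ for every $t$. The equation passes to the limit, and the bounds follow by lower semicontinuity.
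\end{proof}

\section{The problem with delayed vorticity}\label{sec:delay}

Sections \ref{sec:delay}--\ref{sec:back} prove the following local result.

\begin{proposition}\label{prop:local}
For every $e>0$ there is $\tau>0$ with the following property. If the data are admissible, $\|\eta_0-\bar\eta\|_*\leq\delta$, $F_0=\Psi_{\eta_0}(F)$ and $\mathscr E_0<e$, then there is a weak solution on $[0,\tau)$ which satisfies \eqref{eq:vort}.
\end{proposition}

We first choose $\tau\leq1$. Consider a path starting at $\eta_0$ along which $E(\eta)\leq e$ and $\|\partial_t\eta\|_H^2\leq2e$. For $t\leq1$ it is bounded in $V$ in terms of $e$ and $\bar\eta$. By \eqref{eq:ehrling} there is $\tau$, independent of the path and of the data, such that
\begin{equation}\label{eq:stay}
\|\eta(t)-\eta_0\|_*\leq\delta/2\qquad\text{for }t\leq\tau.
\end{equation}

\subsection{Approximation of the data}
Let $\alpha_0$, $U_0$, $\theta_0$ and $J_0$ be the quantities associated with the data, and let $\ell_0(f)=\int_FU_0\cdot\nabla f\dx$. We claim that there are $v_{0,N}\in V$ with
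\[
\lambda_{\eta_0}(v_{0,N})=0,\qquad v_{0,N}\to\eta_1\text{ in }H,\qquad\ell_{\eta_0,v_{0,N}}\to\ell_0\text{ in }W^{1,2}(F)^*.
\]
In case (S) we have $\ell_0=\ell_{\eta_0,\eta_1}$. So it suffices to approximate $\eta_1$ in $H$ and to correct by a multiple of $\zeta$.

In case (B) we use the Hahn--Banach theorem. Suppose that $a\in H$ and $f\in W^{1,2}(F)$ satisfy $(a,v)_H+\ell_{\eta_0,v}(f)=0$ for all $v\in V$ with $\lambda_{\eta_0}(v)=0$. Taking $v$ with compact support in $Q$ gives $a=0$. Hence there is $c\in\R$ with $\ell_{\eta_0,v}(f-c)=0$ for all $v\in V$, which means that $f=c$ on $\bar\eta(\Gamma)$. Admissibility gives $(a,\eta_1)_H+\ell_0(f)=0$, and the claim follows. In case (F3) we argue without symmetry and average afterwards.

Let $\theta_{0,N}$ be the truncation of $\theta_0$ at height $N$. Let $a_N$ be the Biot--Savart field in $\R^n$ of the vorticity $\chi_FJ_0(\theta_{0,N}-\theta_0)\bk$, which is solenoidal in case (F3) by symmetry. Then $a_N\to0$ in $L^2(F)$. By Lemma \ref{lem:neumann},
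\begin{equation}\label{eq:data}
\alpha_{0,N}:=\mathfrak a\big(\eta_0,\mathbb P(\alpha_0+a_N),\ell_{\eta_0,v_{0,N}}\big)\to\alpha_0\text{ in }L^2,\qquad\curl\alpha_{0,N}=J_0\theta_{0,N}\bk.
\end{equation}
The energies $\mathscr E_{0,N}$ of these data converge to $\mathscr E_0$, and we may assume $\mathscr E_{0,N}\leq e$. Finally, we choose increasing finite-dimensional spaces $V_N\subset V$ with dense union and $\zeta,v_{0,N}\in V_N$.

\subsection{The Lagrangian system}
For $\eta\in\mathcal U$ and $\bv=(v,Z)\in V_N\times L^2_\sigma$ we set
\begin{gather*}
U_\eta(\bv)=\Pi(KLv)+Z,\qquad m_\eta(\bv)=U_\eta(\bv)-KLv,\\
g_\eta(\bv,\bv')=(v,v')_H+\int_F\mathbb A^{-1}U_\eta(\bv)\cdot U_\eta(\bv')\dx.
\end{gather*}
Suppose that $\lambda_\eta(v)=0$. By \eqref{eq:Pi}, as $Z$ varies, $U_\eta(\bv)$ runs through all fluid velocities compatible with the velocity $v$ of the structure. The field $m_\eta(\bv)$ is the flux relative to the moving coordinates, and $\frac12g_\eta(\bv,\bv)$ is the total kinetic energy. The form $g_\eta$ depends smoothly on $\eta$. For fixed $N$ it is coercive on $V_N\times L^2_\sigma$, uniformly in $\eta\in\mathcal U$.

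Let $h>0$. We seek $\eta(t)\in\eta_0+V_N$, $\bv=(\partial_t\eta,Z)$, a multiplier $\sigma(t)\in\R$ and a function $\theta$ with the following properties, where $m=m_\eta(\bv)$.
\begin{itemize}
\item The volume is conserved, $\lambda_\eta(\partial_t\eta)=0$, and for all $\bv'=(\varphi,Z')\in V_N\times L^2_\sigma$
\begin{equation}\label{eq:lagrange}
\begin{aligned}
\ddt g_\eta(\bv,\bv')-\frac12D_\eta g_\eta[\varphi](\bv,\bv)&+\int_F\theta(t-h)\,m^\perp\cdot m_\eta(\bv')\dx\\
&+\langle DE(\eta)+D_2R(\eta,\partial_t\eta),\varphi\rangle=\sigma\lambda_\eta(\varphi).
\end{aligned}
\end{equation}
\item The function $\theta$ solves \eqref{eq:transport}, and $\theta(t)=\theta_{0,N}$ for $t\leq0$.
\item At $t=0$ we have $\eta=\eta_0$, $\partial_t\eta=v_{0,N}$ and $U_\eta(\bv)=\mathbb A\alpha_{0,N}$.
\end{itemize}

\begin{lemma}\label{lem:delay}
This problem has a solution on $[0,\tau]$ for which $\bv$ is Lipschitz in time. It satisfies \eqref{eq:stay} and, for all $t$,
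\begin{gather}
\frac12g_\eta(\bv,\bv)+E(\eta)+2\int_0^tR(\eta,\partial_t\eta)\ds=\mathscr E_{0,N},\label{eq:energyN}\\
\|J^{1/p}\theta\|_{L^p(F)}\leq\|\omega_0\|_{L^p(F_0)},\qquad\|\theta\|_{L^\infty(F)}\leq N.\label{eq:vortN}
\end{gather}
Moreover $\|m\|_{W^{1,\infty}(0,\tau;L^2)}\leq C_N$ with $C_N$ independent of $h$.
\end{lemma}

\begin{proof}
Suppose that the solution is known up to time $lh<\tau$, $l\geq0$. On the next interval of length $h$ the coefficient $\theta(t-h)$ is given and bounded by $N$. Since $g_\eta$ is coercive, \eqref{eq:lagrange} takes the form
\[
\partial_t\eta=v,\qquad\partial_t\bv=\Phi(t,\eta,\bv)+\sigma\,g_\eta^{-1}\lambda_\eta.
\]
Here $\Phi$ is measurable in $t$, and locally bounded and locally Lipschitz in $(\eta,\bv)$, uniformly in $t$ and $h$. By \eqref{eq:korn} the functional $\lambda_\eta$ does not vanish on $V_N$, so $\lambda_\eta(g_\eta^{-1}\lambda_\eta)>0$. Therefore the requirement $\ddt\lambda_\eta(v)=0$ determines $\sigma$ as a function of $(t,\eta,\bv)$ with the same properties as $\Phi$. The Picard--Lindel\"of theorem in Hilbert spaces gives a local solution, and it satisfies $\lambda_\eta(v)=0$.

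We expand the time derivative in \eqref{eq:lagrange} and insert $\bv'=\bv(t)$. The first two terms give $\ddt\frac12g_\eta(\bv,\bv)$. The delayed term vanishes because $m^\perp\cdot m=0$, and so does the right-hand side. This proves \eqref{eq:energyN}. Consequently $\bv$ stays bounded and, by \eqref{eq:stay}, $\eta$ stays in a compact subset of $\mathcal U\cap(\eta_0+V_N)$. So the solution extends up to time $\min\{(l+1)h,\tau\}$. The differential equation bounds $\partial_t\bv$, and hence $\partial_tm$, independently of $h$.

By \eqref{eq:Pi} and \eqref{eq:piola} we have, with $w=L\partial_t\eta=\partial_t\Psi$,
\[
\int_Fm\cdot\nabla f\dx=\big(\Div(Kw)\big)(f)=\int_Ff\,J\tr\D w\dx=\ddt\int_FJf\dx.
\]
Lemma \ref{lem:transport} now extends $\theta$ to the new interval and preserves \eqref{eq:vortN}. The claim follows by induction on $l$.
\end{proof}

\subsection{The defect in Kelvin's theorem}
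Let $U=U_\eta(\bv)$, $\alpha=\mathbb A^{-1}U$ and $\tilde\theta=\theta(\cdot-h)$. Then \eqref{eq:kinref} holds. The choice $\varphi=0$ in \eqref{eq:lagrange} gives
\begin{equation}\label{eq:kelvinN}
\partial_t\mathbb P\alpha=-\mathbb P(\tilde\theta m^\perp).
\end{equation}
Because of the delay, $\curl\alpha$ need not equal $J\theta\bk$. We therefore compare $\alpha$ with
\[
\gamma(t)=\alpha_{0,N}-\int_0^t\theta\,m^\perp\ds.
\]

\begin{lemma}\label{lem:defect}
For all $t$ we have $\curl\gamma=J\theta\bk$ and $\|\mathbb P(\alpha-\gamma)\|_{L^2}\leq C_Nh$.
\end{lemma}

\begin{proof}
By \eqref{eq:perp}, \eqref{eq:data} and \eqref{eq:transport},
\[
\curl\gamma(t)=\Big(J_0\theta_{0,N}-\int_0^t\dv(\theta m)\ds\Big)\bk=(J\theta)(t)\,\bk.
\]
By \eqref{eq:kelvinN}, $\mathbb P(\gamma-\alpha)(t)$ is the projection of $\int_0^t(\tilde\theta-\theta)m^\perp\ds$. For $t\leq h$ the estimate is clear. For $t>h$ this integral equals
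\[
\int_0^h\theta_{0,N}m^\perp\ds+\int_0^{t-h}\theta(s)\big(m(s+h)-m(s)\big)^\perp\ds-\int_{t-h}^t\theta m^\perp\ds.
\]
Each term is bounded by $C_Nh$ in $L^2(F)$, by Lemma \ref{lem:delay}.
\end{proof}

From now on we take $h=h_N\leq1/N$ so small that $C_Nh_N\leq1/N$ in Lemma \ref{lem:defect}.

\subsection{The equation for the structure}
Let $\mathcal X=C([0,\tau];C^1(\overline F;\R^n))\cap W^{1,2}(0,\tau;\mathbb L)$. By \eqref{eq:ehrling}, $L$ maps $\mathcal Y_\tau$ into $\mathcal X$. Let $\mathbb T(a)=a\otimes a-\frac12|a|^2\mathbb I$. For $\xi\in\mathcal X$ we define, with $w=L\partial_t\eta$ and $\hat u=A^{-\top}\alpha$,
\begin{equation}\label{eq:F}
\begin{aligned}
G(\xi)&=K\partial_t\xi+K'[\xi]w\in L^2(0,\tau;\mathbb L),\\
\mathfrak f(\xi)&=\int_F\Big(\alpha\cdot\Pi G(\xi)+J\,\mathbb T(\hat u):\D\xi+\tilde\theta\,m^\perp\cdot\mathcal B(J\tr\D\xi)\Big)\dx,\\
\mathcal F(\xi)&=\int_F\alpha_{0,N}\cdot\Pi(K\xi)(0)\dx+\int_0^\tau\mathfrak f(\xi)\dt.
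\end{aligned}
\end{equation}
We have $\mathbb A^{-1}U\cdot U=|AU|^2/J$ and $AU=J\hat u$. Differentiating with respect to $\eta$ we find, with $\xi=L\varphi$,
\[
\frac12D_\eta g_\eta[\varphi](\bv,\bv)=\int_F\Big(J\,\mathbb T(\hat u):\D\xi+\alpha\cdot\Pi(K'[\xi]w)\Big)\dx.
\]
Also $m_\eta((\varphi,0))=-\mathcal B(J\tr\D\xi)$ by \eqref{eq:piola}. Hence \eqref{eq:lagrange} with $Z'=0$ gives
\begin{equation}\label{eq:structN}
\begin{aligned}
&\ddt\Big((\partial_t\eta,\varphi)_H+\int_F\alpha\cdot\Pi(KL\varphi)\dx\Big)\\
&\qquad=(\partial_t\eta,\partial_t\varphi)_H+\mathfrak f(L\varphi)-\langle DE(\eta)+D_2R(\eta,\partial_t\eta),\varphi\rangle
\end{aligned}
\end{equation}
for all $\varphi\in W^{1,2}(0,\tau;V_N)$ with $\lambda_\eta(\varphi)=0$.

A general $\varphi\in W^{1,2}(0,\tau;V_N)$ becomes admissible after the correction
\begin{equation}\label{eq:circ}
\varphi^\circ=\varphi-c\,\zeta,\qquad c=\lambda_\eta(\varphi)/\lambda_\eta(\zeta).
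\end{equation}
The second derivative of the volume is symmetric, so $\ddt\lambda_\eta(\varphi)=\int_{\partial F}G(L\varphi)\cdot\nu\dS$. Together with \eqref{eq:korn} this yields
\begin{equation}\label{eq:cdot}
|c|\leq C\|\varphi\|_*,\qquad|\partial_tc|\leq C\big(\|\partial_t\varphi\|_Y+\|\varphi\|_*\|\partial_t\eta\|_Y\big),
\end{equation}
with $C$ independent of $N$.

\section{Removal of the approximation (\texorpdfstring{$N\to\infty$}{N to infinity})}\label{sec:limit}

\subsection{Uniform bounds}
We attach the index $N$ to the objects of Section \ref{sec:delay} and do not relabel subsequences. By \eqref{eq:energyN}, \eqref{eq:vortN} and \eqref{eq:korn},
\begin{equation}\label{eq:bounds}
\sup_{t\in[0,\tau]}\Big(\|\eta_N\|_V+\|DE(\eta_N)\|_{V^*}+\|\partial_t\eta_N\|_H+\|(\alpha_N,m_N,\theta_N)\|_{L^2(F)}\Big)+\int_0^\tau\|\partial_t\eta_N\|_Y^2\dt\leq C.
\end{equation}
Using \eqref{eq:ehrling} we find a subsequence and limits $\eta\in\mathcal Y_\tau$, $\alpha$ and $\theta$ such that
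\begin{equation}\label{eq:weakconv}
\begin{gathered}
\sup_t\|\eta_N-\eta\|_*\to0,\qquad\eta_N(t)\rightharpoonup\eta(t)\text{ in }V\text{ for all }t,\\
\partial_t\eta_N\rightharpoonup\partial_t\eta\text{ in }L^2(0,\tau;Y),\qquad(\alpha_N,\theta_N,\tilde\theta_N)\rightharpoonup^*(\alpha,\theta,\theta)\text{ in }L^\infty(0,\tau;L^2(F)).
\end{gathered}
\end{equation}
The sequences $\theta_N$ and $\tilde\theta_N$ have the same limit because $h_N\to0$. By \eqref{eq:stay} we have $\eta(t)\in\mathcal U$ for all $t$. Symbols without an index now refer to the limit. In particular $U=\mathbb A\alpha$, $w=L\partial_t\eta$ and $m=U-Kw$.

\subsection{Strong convergence of the fluid velocity}

\begin{lemma}\label{lem:strong}
Along a subsequence, $\alpha_N\to\alpha$ and $m_N\to m$ in $L^2((0,\tau)\times F)$, and $(\partial_t\eta_N,\zeta)_H\to(\partial_t\eta,\zeta)_H$ in $L^2(0,\tau)$. In case {\rm(B)} also $\partial_t\eta_N\to\partial_t\eta$ in $L^2(0,\tau;H)$. Moreover $\curl\alpha=J\theta\bk$.
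\end{lemma}

\begin{proof}
\emph{Step 1: The solenoidal part.} By Lemma \ref{lem:defect} and \eqref{eq:bounds}, the fields $\mathbb P\gamma_N(t)$ are bounded in $X\cap L^2_\sigma$. Hence they lie in a compact subset of $L^2$. For $Z$ in the dense subspace $L^2_\sigma\cap L^\infty$ of $L^2_\sigma$ we have
\[
\Big|\int_F(\gamma_N(t)-\gamma_N(s))\cdot Z\dx\Big|\leq C|t-s|\,\|Z\|_{L^\infty}.
\]
By the Arzel\`a--Ascoli theorem, a subsequence of $\mathbb P\gamma_N$ converges in $C([0,\tau];L^2)$ to some $\beta$. By the choice of $h_N$, so does $\mathbb P\alpha_N$. In particular $\beta=\mathbb P\alpha$ and $\curl\alpha=\curl\beta=J\theta\bk$.

\emph{Step 2: The momenta.} Let $\varphi\in\bigcup_NV_N$ be independent of time and let $\varphi_N^\circ$ be its correction \eqref{eq:circ} with respect to $\eta_N$. For large $N$ consider
\[
\mathfrak p_N^\varphi=(\partial_t\eta_N,\varphi_N^\circ)_H+\int_F\alpha_N\cdot\Pi(K_NL\varphi_N^\circ)\dx.
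\]
By \eqref{eq:structN}, \eqref{eq:cdot} and \eqref{eq:bounds}, these functions are bounded in $W^{1,2}(0,\tau)$. For the vorticity term we use here that $\mathcal B$ maps $L^\infty$ boundedly to $L^\infty$. A diagonal argument over a countable basis gives a subsequence along which $\mathfrak p_N^\varphi(t)$ converges for all $t$ and all such $\varphi$.

\emph{Step 3: Convergence at a fixed time.} Fix $t$ and consider any further subsequence along which $\partial_t\eta_N(t)\rightharpoonup v$ in $Y$. Then $\lambda_{\eta(t)}(v)=0$. By \eqref{eq:kinref}, Step 1 and Lemma \ref{lem:neumann},
\[
\alpha_N(t)=\mathfrak a\big(\eta_N,\mathbb P\alpha_N,\ell_{\eta_N,\partial_t\eta_N}\big)(t)\to\alpha_v:=\mathfrak a\big(\eta(t),\beta(t),\ell_{\eta(t),v}\big)\qquad\text{in }L^2(F).
\]
We claim that $v$ does not depend on the subsequence. Let $v'$ be another such limit and $d=v-v'$. Then $\alpha_v-\alpha_{v'}=\mathfrak a(\eta(t),0,\ell_{\eta(t),d})$ is a gradient $\nabla\phi$. Step 2 gives
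\[
(d,\varphi^\circ)_H+\int_F\nabla\phi\cdot\Pi(KL\varphi^\circ)\dx=0
\]
for $\varphi\in\bigcup_NV_N$, and by density for all $\varphi\in Y$. We take $\varphi=d$, for which $\varphi^\circ=d$. By \eqref{eq:Pi},
\[
0=\|d\|_H^2+\ell_{\eta(t),d}(\phi)=\|d\|_H^2+\int_F\mathbb A\nabla\phi\cdot\nabla\phi\dx.
\]
Hence $d=0$.

\emph{Step 4: Conclusion.} Let $S$ be a compact linear operator from $Y$ to a Banach space. For $\Lambda>0$ let $I_N=\{t:\|\partial_t\eta_N(t)\|_Y\leq\Lambda\}$. Step 3 and the weak compactness of balls in $Y$ show that for every $t$
\[
\chi_{I_N\cap I_{N'}}(t)\Big(\|\alpha_N-\alpha_{N'}\|_{L^2(F)}+\|S\partial_t\eta_N-S\partial_t\eta_{N'}\|\Big)(t)\to0\qquad\text{as }N,N'\to\infty.
\]
By \eqref{eq:bounds} the complement of $I_N$ has measure at most $C\Lambda^{-2}$. So $\alpha_N$ and $S\partial_t\eta_N$ are Cauchy sequences in measure on $(0,\tau)$. We apply this to $S=L:Y\to L^2(F)$, to $S=(\cdot,\zeta)_H$ and, in case (B), to the embedding $Y\to H$. All the resulting sequences are bounded uniformly in time, so they converge in $L^2$ in time. The limits are identified by \eqref{eq:weakconv}. Finally, $m_N=\mathbb A_N\alpha_N-K_NL\partial_t\eta_N$ converges as well.
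\end{proof}

Define $u$ on $F(t)=\Psi_{\eta(t)}(F)$ by $u\circ\Psi=A^{-\top}\alpha$. Passing to the limit in \eqref{eq:kinref} gives \eqref{eq:kin}. The inequalities \eqref{eq:energy} and \eqref{eq:vort} follow from \eqref{eq:energyN}, \eqref{eq:vortN} and \eqref{eq:theta} by weak lower semicontinuity, after integration against a non-negative function of time. It remains to prove the momentum equation.

\subsection{The limit equations}
From \eqref{eq:kelvinN} and Lemma \ref{lem:strong} we obtain
\begin{equation}\label{eq:kelvin}
\int_F\alpha_0\cdot Z(0)\dx+\int_0^\tau\!\!\int_F\big(\alpha\cdot\partial_tZ-\theta\,m^\perp\cdot Z\big)\dx\dt=0
\end{equation}
for all $Z\in C^1([0,\tau];L^2_\sigma\cap L^\infty)$ with $Z(\tau)=0$.

We define $G$ and $\mathcal F$ for the limit by \eqref{eq:F}, with $\theta$ and $\alpha_0$ in place of $\tilde\theta$ and $\alpha_{0,N}$. Suppose that $\xi_N\to\xi$ in $C([0,\tau];C^1(\overline F))$ and $\partial_t\xi_N\rightharpoonup\partial_t\xi$ in $L^2(0,\tau;\mathbb L)$. Then $G_N(\xi_N)\rightharpoonup G(\xi)$ in $L^2(0,\tau;\mathbb L)$, and $\mathcal B(J_N\tr\D_N\xi_N)$ converges uniformly. So Lemma \ref{lem:strong} and \eqref{eq:data} imply
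\begin{equation}\label{eq:Fconv}
\mathcal F_N(\xi_N)\to\mathcal F(\xi).
\end{equation}

\begin{lemma}\label{lem:struct}
For all $\varphi\in\mathcal Y_\tau$ with $\varphi(\tau)=0$ and $\lambda_\eta(\varphi)=0$ we have
\begin{equation}\label{eq:struct}
\mathcal F(L\varphi)+(\eta_1,\varphi(0))_H+\int_0^\tau(\partial_t\eta,\partial_t\varphi)_H\dt=\int_0^\tau\langle DE(\eta)+D_2R(\eta,\partial_t\eta),\varphi\rangle\dt.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $D\Eh(\eta_N)\rightharpoonup^*\Xi$ in $L^\infty(0,\tau;V^*)$. Let $\varphi\in\mathcal Y_\tau$ with $\varphi(\tau)=0$, without the volume constraint. Mollification in time and the density of $\bigcup_NV_N$ give $\varphi_N\in C^1([0,\tau];V_N)$ which vanish at $\tau$, are bounded in $L^\infty(0,\tau;V)$, and converge to $\varphi$ in $L^2(0,\tau;V)\cap W^{1,2}(0,\tau;Y)$. By \eqref{eq:ehrling} they converge uniformly in $\|\cdot\|_*$.

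Let $\varphi_N^\circ=\varphi_N-c_N\zeta$ and $\varphi^\circ=\varphi-c\zeta$ be the corrections \eqref{eq:circ} with respect to $\eta_N$ and $\eta$. Then $c_N\to c$ uniformly and, by \eqref{eq:cdot}, weakly in $W^{1,2}(0,\tau)$. We insert $\varphi_N^\circ$ in \eqref{eq:structN} and integrate in time. The fluid terms converge by \eqref{eq:Fconv}. The inertial term
\[
\int_0^\tau\Big((\partial_t\eta_N,\partial_t\varphi_N)_H-\partial_tc_N\,(\partial_t\eta_N,\zeta)_H\Big)\dt
\]
converges by Lemma \ref{lem:strong}. The term with $D\El$ converges by E1 and dominated convergence. The term with $D_2R$ converges because $\nabla\eta_N$ and $\nabla\varphi_N^\circ$ converge uniformly. We obtain \eqref{eq:struct} for $\varphi^\circ$, with $\Xi$ in place of $D\Eh(\eta)$.

In case (S), $D\Eh$ is linear, so $\Xi=D\Eh(\eta)$. In case (B) we repeat the limit with
\[
\varphi_N=(\tau-t)(\eta_N-\eta_0),\qquad\varphi=(\tau-t)(\eta-\eta_0).
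\]
Now $\varphi_N\to\varphi$ uniformly in $\|\cdot\|_*$, weakly in $V$ for each $t$, weakly in $W^{1,2}(0,\tau;Y)$ and, by Lemma \ref{lem:strong}, strongly in $W^{1,2}(0,\tau;H)$. This suffices for all terms except $\int_0^\tau\langle D\Eh(\eta_N),\varphi_N\rangle\dt$. Comparison with the equation already obtained for $\varphi^\circ$ shows that this term tends to $\int_0^\tau\langle\Xi,\varphi\rangle\dt$. Since $q>2$, it follows that
\[
\int_0^\tau(\tau-t)\|\nabla^2(\eta_N-\eta)\|_{L^q}^q\dt\leq C\int_0^\tau(\tau-t)\langle D\Eh(\eta_N)-D\Eh(\eta),\eta_N-\eta\rangle\dt\to0.
\]
Hence $\Xi=D\Eh(\eta)$ in this case too. If $\lambda_\eta(\varphi)=0$, then $\varphi^\circ=\varphi$, and the proof is complete.
\end{proof}

\section{The Eulerian momentum equation and continuation}\label{sec:euler}

\subsection{Inner variations}
The functional $\mathcal F$ represents the force of the fluid on the structure. It should therefore depend only on the boundary values of its argument.

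\begin{lemma}\label{lem:inner}
If $\xi\in\mathcal X$ satisfies $\xi(\tau)=0$ and $\xi=0$ on $[0,\tau]\times\partial F$, then $\mathcal F(\xi)=0$.
\end{lemma}

\begin{proof}
Choose $\chi_\varepsilon\in C_c^\infty(F;[0,1])$ with $\chi_\varepsilon=1$ at distance at least $\varepsilon$ from $\partial F$ and $|\nabla\chi_\varepsilon|\leq C/\varepsilon$. As $\xi$ vanishes on $\partial F$, the gradients $\nabla(\chi_\varepsilon\xi)$ are uniformly bounded and converge pointwise to $\nabla\xi$. By dominated convergence it therefore suffices to prove \eqref{eq:in1} and \eqref{eq:in3} below for fields $\xi$ with compact support in $F$.

\emph{Step 1.} We claim that for all $a\in X$
\begin{equation}\label{eq:in1}
\ddt\int_Fa\cdot K\xi\dx=\int_F\Big(a\cdot G(\xi)-\frac1J\,K\xi\cdot(\Curl a)Kw\Big)\dx.
\end{equation}
This identity contains only first derivatives of $\Psi$ and $\xi$, and no spatial derivatives of $w=\partial_t\Psi$ or $\partial_t\xi$. By mollification in space and by density we may thus assume that $\Psi$, $\xi$ and $a$ are smooth in $x$. Then $\partial_t(K\xi)-G(\xi)=K'[w]\xi-K'[\xi]w$. With $\check\xi=\xi\circ\Psi^{-1}$ and $\check w=w\circ\Psi^{-1}$, the formula for $K'$ gives
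\[
K'[w]\xi-K'[\xi]w=K\big[\dv(\check\xi\otimes\check w-\check w\otimes\check\xi)\big]\circ\Psi,
\]
where the divergence acts on the second index. Write $a=A^\top(\check a\circ\Psi)$. A change of variables and an integration by parts yield
\[
\int_Fa\cdot\big(K'[w]\xi-K'[\xi]w\big)\dx=-\int_{\Psi(F)}\check\xi\cdot(\Curl\check a)\check w\dx.
\]
By \eqref{eq:pull} this is \eqref{eq:in1}.

\emph{Step 2.} By \eqref{eq:Pi} and \eqref{eq:piola}, the field
\[
Z=\Pi(K\xi)=K\xi-\mathcal B(J\tr\D\xi)
\]
belongs to $C([0,\tau];L^2_\sigma\cap L^\infty)$. On $\partial F$ the vector $K^\top\nu$ depends only on the tangential derivatives of $\Psi$, and those of $\xi$ vanish. Hence $K'[\xi]^\top\nu=0$ and $G(\xi)\cdot\nu=0$ on $\partial F$. So \eqref{eq:in1} with $a=\nabla f$ states that $\partial_t\Div(K\xi)=\Div G(\xi)$ in $W^{1,2}(F)^*$. We apply $\mathcal B$ and subtract the result from \eqref{eq:in1}. This shows that $Z\in W^{1,2}(0,\tau;X^*)$ with
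\[
\langle\partial_tZ,a\rangle=\int_F\Big(a\cdot\Pi G(\xi)-\frac1J\,K\xi\cdot(\Curl a)Kw\Big)\dx.
\]
Extend $Z$ by zero beyond $\tau$ and insert the averages $\frac1\varepsilon\int_t^{t+\varepsilon}Z\ds$ in \eqref{eq:kelvin}. By Lemma \ref{lem:strong} we have $\alpha\in L^\infty(0,\tau;X)$, so we may let $\varepsilon\to0$. Since $(\Curl\alpha)z=J\theta z^\perp$, we obtain
\[
\int_F\alpha_0\cdot Z(0)\dx+\int_0^\tau\!\!\int_F\big(\alpha\cdot\Pi G(\xi)-\theta\,m^\perp\cdot Z\big)\dx\dt=\int_0^\tau\!\!\int_F\theta\,(Kw)^\perp\cdot K\xi\dx\dt.
\]
We use this in \eqref{eq:F}, together with $\mathcal B(J\tr\D\xi)=K\xi-Z$ and $m+Kw=U$. The result is
\begin{equation}\label{eq:in2}
\mathcal F(\xi)=\int_0^\tau\!\!\int_F\Big(J\,\mathbb T(\hat u):\D\xi+\theta\,U^\perp\cdot K\xi\Big)\dx\dt.
\end{equation}

\emph{Step 3.} For a.a.\ $t$ the field $u(t)$ is solenoidal and has square integrable curl. Hence it belongs to $W^{1,2}_{\mathrm{loc}}(F(t))$, and $\dv\mathbb T(u)=(\Curl u)u$. Using \eqref{eq:pull} once more,
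\begin{equation}\label{eq:in3}
\int_FJ\,\mathbb T(\hat u):\D\xi\dx=-\int_{F(t)}\check\xi\cdot(\Curl u)u\dx=-\int_F\theta\,U^\perp\cdot K\xi\dx.
\end{equation}
Thus the right-hand side of \eqref{eq:in2} vanishes.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}\label{sec:back}
Let $(b,\varphi)$ be a pair of test functions as in Definition \ref{def:weak}, extended by zero up to time $\tau$. In case (F3) every term of \eqref{eq:mom} is linear in $(b,\varphi)$ and invariant under rotations of this pair. After averaging we may therefore assume that the pair is equivariant.

The field $\xi=b\circ\Psi$ belongs to $\mathcal X$ and coincides with $L\varphi$ on $\partial F$. We have $\D\xi=\nabla b\circ\Psi$, so $\tr\D\xi=0$ on $\overline F$. By \eqref{eq:piola} this gives $\lambda_\eta(\varphi)=0$ and $\Pi(K\xi)=K\xi$. Further, $\partial_t\xi=\partial_tb\circ\Psi+(\D\xi)w$ and $K'[\xi]=-K\D\xi$, whence
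\[
G(\xi)=K(\partial_tb\circ\Psi).
\]
The fluid region is open in space-time, so $\dv\partial_tb=0$ in $F(t)$. By \eqref{eq:piola} again, $\Pi G(\xi)=G(\xi)$. Lemma \ref{lem:inner} and a change of variables now give
\[
\mathcal F(L\varphi)=\mathcal F(\xi)=\int_{F_0}u_0\cdot b(0)\dx+\int_0^\tau\!\!\int_{F(t)}\big(u\cdot\partial_tb+u\otimes u:\nabla b\big)\dx\dt.
\]
Hence \eqref{eq:struct} is \eqref{eq:mom}.\qed

\subsection{Proof of Theorem \ref{thm:main}}
In this proof all solutions are required to satisfy \eqref{eq:vort}. We call a time $t$ \emph{good} for a solution if $\partial_t\eta(t)\in Y$, if \eqref{eq:energy}, \eqref{eq:kin} and \eqref{eq:vort} hold at $t$, and if $t$ is a Lebesgue point of $(\partial_t\eta,u)$ in $H\times L^2(\R^n;\R^n)$. Almost every time is good, and the state at a good time is an admissible datum.

Suppose that we stop a solution at a good time $t$ and continue with a solution which starts from that state. The result is again a solution. Indeed, the inequalities \eqref{eq:energy} and \eqref{eq:vort} can be chained. For \eqref{eq:mom} we multiply the test functions of the first solution by cut-off functions which increase to $\chi_{[0,t)}$. In the limit this produces terms at time $t$ which cancel the initial terms of the second solution.

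Let $t_0=0$. Given the state at time $t_j$, let $T_j$ be the supremum of all $T\leq1$ for which there is a solution of duration $T$ starting from it. Proposition \ref{prop:local} with $\bar\eta=\eta(t_j)$ shows that $T_j>0$. We choose a solution of duration greater than $T_j/2$ and stop it at a good time $t_{j+1}\geq t_j+T_j/2$. In this way we obtain a solution on $[0,T_*)$ with $T_*=\lim_jt_j$.

Assume that $T_*<\infty$. Then $T_j\to0$. By \eqref{eq:energy}, $\eta$ is Lipschitz in $H$ and bounded in $V$ on $[0,T_*)$. So $\eta(t)\to\eta(T_*)$ strongly in $H$ and weakly in $V$. By Assumption \ref{ass:E} we have $\eta(T_*)\in\mathcal O$ and
\begin{equation}\label{eq:final}
E(\eta(T_*))\leq\mathscr E_0.
\end{equation}
Suppose that $\eta(T_*)$ is contact-free. We apply Proposition \ref{prop:local} with $\bar\eta=\eta(T_*)$, $F=F(T_*)$ and $e=\mathscr E_0+1$. By \eqref{eq:ehrling}, the state at $t_j$ satisfies its hypotheses for large $j$. Hence $T_j\geq\tau$ for large $j$, a contradiction.\qed

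\subsection{Proof of Corollary \ref{cor:global}}
If $T_*<\infty$, then $\eta(T_*)$ is not injective, and \eqref{eq:final} gives $e_*\leq\mathscr E_0$. This proves the first claim.

By the Li--Yau inequality \cite{LY}, a smooth closed immersed surface in $\R^3$ with a double point satisfies $\int\mathsf H^2\dS\geq8\pi$. An immersion in $W^{3,2}$ with a double point can be approximated in $W^{3,2}$ by smooth immersions with a double point. Hence $e_*\geq8\pi\kappa_b$ for the shell.

For the bulk solid, suppose that $\eta_j\in\mathcal O$ are not injective and $E(\eta_j)\to0$. After translations the sequence is bounded in $V$. A subsequence converges weakly to some $\bar\eta\in\mathcal O$ with $\nabla^2\bar\eta=0$. Since $Q$ is connected, $\bar\eta$ is an invertible affine map, and so it is contact-free. By Lemma \ref{lem:chart} we have $\|\eta_j-\bar\eta\|_*\to0$. Hence $\eta_j=\Psi_{\eta_j}\circ\bar\eta$ is injective for large $j$, a contradiction.\qed

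\end{document}
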